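\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand\RR{{\mathbb R}}
\newcommand\ZZ{{\mathbb Z}}
\newcommand\bad{{\rm Bad}}
\newcommand\sys{{\rm Sys}}
\newcommand\hol{{\rm Hol}}
\newcommand\one{{\mathbf 1}}
\newcommand\cC{{\mathcal C}}
\newcommand\cE{{\mathcal E}}
\newcommand\cH{{\mathcal H}}
\newcommand\cM{{\mathcal M}}
\newcommand\cN{{\mathcal N}}
\newcommand\cS{{\mathcal S}}
\newcommand\cU{{\mathcal U}}
\newcommand\cZ{{\mathcal Z}}

\begin{document}

\title[Dimension of bounded directions]{Asymptotics for the dimension of bounded directions on translation surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
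Let $X$ be a translation surface of area one. We show that the directions whose Teichm\"uller geodesic has asymptotic systole at least $\epsilon$ form a set of Hausdorff dimension $1-\frac12c(X)\epsilon^2+o(\epsilon^2)$, where $c(X)$ is a Siegel--Veech constant of the orbit closure of $X$. This holds for every $X$, uniformly over each stratum. It extends Hensley's first order formula from the torus to all translation surfaces and answers a question of Marchese, Trevi\~no and Weil. For almost every surface in any orbit closure we bound the error by $O(\epsilon^{4-\eta})$ for all $\eta>0$. For every Veech surface we bound it by $O(\epsilon^4|\log\epsilon|)$, which is its true order on the torus.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Each direction on a translation surface determines a Teichm\"uller geodesic ray. We study the directions for which the lower limit of the systole along the ray is at least $\epsilon$, and the speed at which their Hausdorff dimension tends to $1$ as $\epsilon\to0$. The leading term is given in \S~\ref{SecMain} for all surfaces, and error terms are given in \S~\ref{SecError}. Both results come from an abstract criterion, stated in \S~\ref{SecAbstract} in terms of three counting properties. The statement that translation surfaces have these properties is in \S~\ref{SecProperties}.

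\medskip

Let $\cH$ be the set of area one surfaces in a stratum of translation surfaces, where marked points are allowed. The group $G:={\rm SL}(2,\RR)$ acts on $\cH$, and we write
$$
g_t:=\begin{pmatrix}e^t&0\\0&e^{-t}\end{pmatrix},\qquad
u_s:=\begin{pmatrix}1&s\\0&1\end{pmatrix},\qquad
r_\theta:=\begin{pmatrix}\cos\theta&-\sin\theta\\ \sin\theta&\cos\theta\end{pmatrix}.
$$
Let $\sys(X)$ be the least length of a saddle connection of $X$. We have $\sys(X)<2$, and the sets $\{\sys\geq\epsilon\}$ are compact. By \cite{EMi,EMM}, the closure $\cM_X$ of the orbit $GX$ is an \emph{affine invariant submanifold}. Every affine invariant submanifold $\cM$ is the support of an ergodic $G$-invariant probability measure $\mu_\cM$, its \emph{affine measure}. In period coordinates the cone over $\mu_\cM$ is Lebesgue measure on a linear subspace, away from a closed null set of self-intersections.

Let $\Lambda(X)\subset\RR^2$ be the set of holonomy vectors of those oriented saddle connections of $X$ which are \emph{shortest in their direction}. This is the resonant set $\mathcal R^{sc}$ of \cite{MTW}, written in cartesian coordinates. Since $\Lambda(gX)=g\Lambda(X)$, the Siegel--Veech formula \cite{Ve,EM} gives a constant $0<c(\cM)<\infty$ such that
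\begin{equation}\label{EqSV}
\int\sum_{v\in\Lambda(Y)}f(v)\,d\mu_\cM(Y)=c(\cM)\int_{\RR^2}f(v)\,dv
\end{equation}
for all Borel functions $f\geq0$. We set $c(X):=c(\cM_X)$. For a torus with one marked point, $c(X)=6/\pi^2$.

\subsection{Bounded geodesics in moduli space}\label{SecMain}

For $X\in\cH$ and $\epsilon>0$ let
$$
\bad^{dyn}(X,\epsilon):=\Big\{\theta\in[-\pi/2,\pi/2[\ ;\ \liminf_{t\to+\infty}\sys(g_tr_\theta X)\geq\epsilon\Big\}.
$$
The union of these sets has full dimension by Kleinbock and Weiss \cite{KW}, and is winning by Chaika, Cheung and Masur \cite{CCM}. Marchese, Trevi\~no and Weil \cite[Theorem 1.1]{MTW} proved that for $\epsilon<\min\{\epsilon_0,\sys(X)\}$
\begin{equation}\label{EqMTW}
1-c_l\frac{\epsilon^\beta}{|\log\epsilon|}\leq\dim\bad^{dyn}(X,\epsilon)\leq1-c_u\frac{\epsilon^2}{|\log\epsilon|}.
\end{equation}
Here $\beta=1/(3m-1)$, where $2\pi m$ is the sum of the cone angles, and $\beta=1$ on Veech surfaces. They asked whether the exponent can be raised to $2$, at least on Veech surfaces.

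On the torus the codimension has order $\epsilon^2$ by Kurzweil \cite{Ku}, and its asymptotic expansion is due to Hensley \cite{He}. The first order term was obtained for systems of linear forms by Simmons \cite{Si}, and for non-uniform Fuchsian lattices by Marchese \cite{Mar}. The last work uses transfer operators. It is the closest to ours, since through the Veech group it concerns Veech surfaces. For general surfaces we know of no earlier improvement of \eqref{EqMTW}.

\begin{theorem}\label{ThmMain}
For any stratum $\cH$ and any $\eta>0$ there is $\epsilon_0>0$ such that, for every $X\in\cH$ and every $0<\epsilon<\epsilon_0$,
$$
\left|\dim\bad^{dyn}(X,\epsilon)-\Big(1-\frac{c(X)}2\,\epsilon^2\Big)\right|\leq\eta\,\epsilon^2.
$$
Moreover $c(X)$ is bounded away from $0$ and $\infty$ on $\cH$.
\end{theorem}

By Lemma \ref{LemThin} below, the codimension is therefore asymptotically proportional to the measure of the region that the geodesic has to avoid:
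$$
1-\dim\bad^{dyn}(X,\epsilon)\sim\frac1\pi\,\mu_{\cM_X}\{\sys<\epsilon\}.
$$
We also obtain the optimal form of \eqref{EqMTW}. The exponent is $2$ on both sides, there is no logarithm, and $\sys(X)$ plays no role.

\begin{corollary}\label{CorJarnik}
There are $c_l,c_u>0$, depending only on $\cH$, such that for every $X\in\cH$ and every $0<\epsilon\leq2$
$$
1-c_l\,\epsilon^2\leq\dim\bad^{dyn}(X,\epsilon)\leq1-c_u\,\epsilon^2.
$$
\end{corollary}

\subsection{Error terms}\label{SecError}

\begin{theorem}\label{ThmError}
Let $\cM$ be an affine invariant submanifold and let $\eta>0$. There are $C,\epsilon_0>0$ such that, for $\mu_\cM$-almost every $X$ and every $0<\epsilon<\epsilon_0$,
$$
-C\epsilon^4|\log\epsilon|\leq\dim\bad^{dyn}(X,\epsilon)-\Big(1-\frac{c(\cM)}2\,\epsilon^2\Big)\leq C\epsilon^{4-\eta}.
$$
For every Veech surface $X$ we have
$$
\dim\bad^{dyn}(X,\epsilon)=1-\frac{c(X)}2\,\epsilon^2+O\big(\epsilon^4|\log\epsilon|\big).
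$$
\end{theorem}

The proofs show that all three statements also hold for packing dimension, and for the intersection of $\bad^{dyn}(X,\epsilon)$ with any non-empty open interval of directions.

\subsection{Diophantine approximations and counting properties}\label{SecAbstract}

For $v=(x,y)$ with $y>0$, call $y(v):=y$ the \emph{height} and $\sigma(v):=x/y$ the \emph{slope} of $v$. Let $\Lambda^+(X)$ be the set of vectors of $\Lambda(X)$ with $y>0$. Their slopes are distinct. Let $\Delta_\epsilon(v)$ be the open interval with center $\sigma(v)$ and length $\epsilon^2/y(v)^2$, and set
$$
\bad(X,\epsilon):=\RR\setminus\bigcap_{L>0}\ \bigcup_{v\in\Lambda^+(X),\ y(v)>L}\Delta_\epsilon(v).
$$

Fix an integer $K\geq2$. We say that $v$ has \emph{level} $k$ if $K^k\leq y(v)<K^{k+1}$. Define an averaging operator and a counting function by
$$
P_K\phi(Y):=\frac1{K^2}\sum_{j=0}^{K^2-1}\phi\big(g_{\log K}\,u_{-j/K^2}Y\big),
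\qquad
F_K(Y):=\sum_{\substack{v\in\Lambda^+(Y)\text{ of level }0\\ 0\leq\sigma(v)<1}}\frac1{y(v)^2}.
$$
A vector $v\in\Lambda^+(Y)$ is \emph{overlapped} if $\Delta_\epsilon(v)$ meets $\Delta_\epsilon(w)$ for some $w\in\Lambda^+(Y)$ with $w\neq v$ and $1\leq y(w)\leq y(v)$. Let $Q^K_{\epsilon,k}(Y)$ be the sum of $y(v)^{-2}$ over the overlapped vectors of level $k$ with $0\leq\sigma(v)<1$. We omit the index $K$ when it is clear.

\begin{definition}\label{DefProperties}
Let $\cZ\subset\cH$ be a $G$-invariant set and $V:\cZ\to[1,\infty[$ a function. Fix $K\geq2$, $b\geq1$, $\tau\in[1/2,1[$ and $0<\lambda_-\leq\lambda_+$. For $0<\epsilon<1$ let $d=d(\epsilon)$ be the least integer with $\tau^d\leq\epsilon^2$. We consider the following inequalities on $\cZ$.
\begin{description}
\item[REC] (Recurrence) $PV\leq V/2+b$.
\item[CNT] (Counting) $\lambda_--b\tau^kV\leq P^kF\leq\lambda_++b\tau^kV$ for all $k\geq0$.
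\item[OVL] (Overlap at most $\omega\geq0$ at scale $\epsilon$) $P^dQ_{\epsilon,2d}\leq\omega+b\epsilon^2V$.
\end{description}
\end{definition}

\begin{theorem}\label{ThmAbstract}
Assume {\rm REC} and {\rm CNT}. There are $C,\epsilon_0>0$, depending only on $K,b,\tau,\lambda_\pm$, such that the following holds for all $X\in\cZ$ and $0<\epsilon<\epsilon_0$.
\begin{enumerate}
\item For any non-empty open interval $J$,
$$
\dim\big(\bad(X,\epsilon)\cap J\big)\geq1-\frac{\lambda_+}{2\log K}\,\epsilon^2-C\epsilon^4|\log\epsilon|.
$$
\item If {\rm OVL} holds for $\epsilon$ and $\omega$, then
$$
\dim\bad(X,\epsilon)\leq1-\frac{\lambda_--\omega}{2\log K}\,\epsilon^2+C\epsilon^4|\log\epsilon|.
$$
The same bound holds for the packing dimension.
\end{enumerate}
\end{theorem}

\subsection{Counting properties of translation surfaces}\label{SecProperties}

\begin{theorem}\label{ThmProperties}
Let $\cM$ be an affine invariant submanifold and $c=c(\cM)$. In each of the following cases there are $K,V,b,\tau$ such that {\rm REC} and {\rm CNT} hold on $\cZ$, and {\rm OVL} holds on $\cZ$ for all small $\epsilon$.
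\begin{enumerate}
\item Given $0<\eta<c$, the set $\cZ$ is the complement in $\cM$ of a suitable finite union of proper affine invariant submanifolds, and
$$
\lambda_\pm=(c\pm\eta)\log K,\qquad\omega=\eta\log K.
$$
\item The set $\cZ\subset\cM$ is a suitable invariant set of full measure, $\lambda_\pm=c\log K$, and $\omega=O_\eta(\epsilon^{2-\eta})$ for every $\eta>0$. If $\cM$ is the orbit of a Veech surface, then $\cZ=\cM$ and $\omega=O(\epsilon^2|\log\epsilon|)$.
\end{enumerate}
\end{theorem}

\subsection{Further comments and questions}

\subsubsection{Sharpness and limits of the results}

By \cite{He}, the real numbers with all partial quotients at most $n$ have dimension $1-6/(\pi^2n)-72\log n/(\pi^4n^2)+O(n^{-2})$. On the square torus, $\dim\bad^{dyn}(X,\epsilon)$ lies between two such dimensions with $n=2\epsilon^{-2}+O(1)$. It thus equals
$$
1-\frac3{\pi^2}\epsilon^2-\frac{36}{\pi^4}\epsilon^4|\log\epsilon|+O(\epsilon^4).
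$$
So the order $\epsilon^4|\log\epsilon|$ in Theorem \ref{ThmError} cannot be improved in general.

We do not know whether this error term holds for every surface. The proof of Theorem \ref{ThmMain} uses measure classification and gives no rate. A rate would follow from an effective form of Proposition \ref{PropEquidistribution}.

\subsubsection{Origin of the methods}

The division into an abstract theorem and a list of properties follows \cite{MTW}. In \S~\ref{SecProofAbstract} the mass removed at one step is estimated from the set that survived several steps earlier. This is the local lemma argument of Peres and Schlag \cite{PS}; see \cite{BV,RS} for related Cantor set and counting arguments. Inequalities like REC go back to Margulis, and were used to bound dimensions in \cite{KKLM,AAEKMU}. Proposition \ref{PropEquidistribution} adapts the proof of the uniform equidistribution theorems of \cite{EMM}. The use of the spectral gap to count saddle connections in \S~\ref{SecAlmostEvery} follows Nevo, R\"uhr and Weiss \cite{NRW}.

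\subsection{Contents of this paper}

Theorem \ref{ThmAbstract} is proved in \S~\ref{SecProofAbstract}, by elementary arguments.

Part (1) of Theorem \ref{ThmProperties} is proved in \S~\ref{SecEvery}. Equidistribution without a rate suffices there, because $F$ does not depend on $\epsilon$.

Part (2) is proved in \S~\ref{SecAlmostEvery}. That section is needed only for Theorem \ref{ThmError}.

The results on geodesics are deduced in \S~\ref{SecGeodesics}.

\section{Hausdorff dimension of $\bad(X,\epsilon)$: proof of Theorem \ref{ThmAbstract}}\label{SecProofAbstract}

\subsection{Cells and renormalization}

A \emph{cell of level} $k\geq0$ is an interval $I=[jK^{-2k},(j+1)K^{-2k}[$ with $j\in\ZZ$. Set
$$
X_I:=g_{k\log K}\,u_{-jK^{-2k}}X=u_{-j}\,g_{k\log K}X.
$$
This matrix maps $\Lambda^+(X)$ onto $\Lambda^+(X_I)$, divides heights by $K^k$, and acts on slopes by $s\mapsto K^{2k}s-j$. The last map sends $I$ to $[0,1[$, and the intervals $\Delta_\epsilon$ of $X$ to those of $X_I$. Hence for $n\geq0$
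\begin{equation}\label{EqRenormalization}
\sum_{\substack{I'\subset I\\ \text{cell of level }k+n}}|I'|\,\phi(X_{I'})=|I|\,P^n\phi(X_I),
\qquad
\sum_{\substack{v\text{ of level }k+n\\ \sigma(v)\in I}}\frac1{y(v)^2}=|I|\,P^nF(X_I).
\end{equation}
In particular $P_{K^n}=P_K^n$ and $F_{K^n}=\sum_{i<n}P_K^iF_K$.

For the rest of this section assume REC and CNT. Constants $C$ depend only on $K,b,\tau,\lambda_\pm$, and $\epsilon$ is small in terms of these. We write $\Delta=\Delta_\epsilon$, and all vectors belong to $\Lambda^+(X)$. Note that $d\leq C|\log\epsilon|$, that $K^{-2d}\leq\epsilon^4$, and that $P^kV\leq2^{-k}V+2b$.

For $v$ of level $k\geq0$, let $D^+(v)$ be the union of the cells of level $k+d$ that meet $\Delta(v)$. Let $D^-(v)$ be the union of those contained in $\Delta(v)$. Then
\begin{equation}\label{EqHoles}
\Big||D^\pm(v)|-\epsilon^2y(v)^{-2}\Big|\leq2K^{-2(k+d)}\leq2K^2\epsilon^4y(v)^{-2}.
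\end{equation}

Each of the two proofs uses a decreasing sequence of sets $E_k\subset[0,1[$, where $E_k$ is a union of cells of level $k+d$. For such a sequence put
$$
Z_k:=|E_k|,\qquad M_k:=\sum_{\substack{I\subset E_k\\ \text{cell of level }k+d}}|I|\,V(X_I).
$$
By \eqref{EqRenormalization} and REC,
\begin{equation}\label{EqDrift}
Z_k\leq M_k,\qquad M_{k+1}\leq M_k/2+bZ_k.
\end{equation}
Let $k\geq2d$ and $j=k-2d$. Then $E_j$ is a union of cells of level $k-d$, so \eqref{EqRenormalization} and CNT give
\begin{equation}\label{EqCount}
\lambda_-Z_j-b\epsilon^2M_j\leq\sum_{\substack{v\text{ of level }k\\ \sigma(v)\in E_j}}\frac1{y(v)^2}\leq\lambda_+Z_j+b\epsilon^2M_j.
\end{equation}

\subsection{Proof of lower bound}

Replacing $X$ by $X_I$ for a cell $I$ with closure in $J$, it suffices to consider $\bad(X,\epsilon)\cap[0,1]$. Fix an integer $k_1\geq2d+\log_2V(X)$. The set
$$
\cC:=[0,1]\setminus\bigcup_{v\text{ of level }\geq k_1}\Delta(v)
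$$
is a compact subset of $\bad(X,\epsilon)$. Put $q:=\lambda_+\epsilon^2+C_1\epsilon^4|\log\epsilon|$, with $C_1$ chosen below. For small $\epsilon$ we have $q\leq2\lambda_+\epsilon^2\leq1/4$. Define $\alpha\in\,]0,1[$ by $K^{2(\alpha-1)}=1-q$. Since $\alpha\geq1-(q+q^2)/(2\log K)$, it is enough to prove that $\cC$ has positive $\alpha$-dimensional Hausdorff measure.

Suppose it does not. A short interval of length $r$ is covered by two cells of length at most $K^2r$. So there is a finite family $\cU$ of cells of levels at least $k_1$, whose union contains a neighborhood of $\cC$, with $\sum_{U\in\cU}|U|^\alpha\leq\epsilon^4$. Obtain $E_k$ from $[0,1[$ by removing the sets $D^+(v)$ for $v$ of level in $[k_1,k[$, and the cells of $\cU$ of level less than $k$. By compactness of $[0,1]$, the set $E_k$ is empty for large $k$. We get a contradiction by proving that
\begin{equation}\label{EqLowerInduction}
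Z_{k+1}\geq(1-q)Z_k\quad\text{for all }k\geq0.
\end{equation}

This is trivial for $k<k_1$. Let $k\geq k_1$, assume \eqref{EqLowerInduction} for all smaller indices, and put $j:=k-2d$. For $i=k_1-2d$ we have $M_i=P^{i+d}V(X)\leq3b=3bZ_i$. If $i<k$ and $M_i\leq4bZ_i$, then \eqref{EqDrift} gives $M_{i+1}\leq3bZ_i\leq4bZ_{i+1}$. Hence $M_j\leq4bZ_j$.

The set $E_k\setminus E_{k+1}$ is contained in $E_j$, and we split it into three parts.
\begin{enumerate}
\item The sets $D^+(v)$ with $v$ of level $k$ and $\sigma(v)\in E_j$ have total length at most $(\lambda_+\epsilon^2+C\epsilon^4)Z_j$, by \eqref{EqHoles} and \eqref{EqCount}.
\item For $v$ of level $k$, the set $D^+(v)$ lies within $\epsilon^2K^{-2k}$ of $\sigma(v)$. So in each cell $I\subset E_j$ of level $k-d$, the sets with $\sigma(v)\notin E_j$ cover a length at most $2\epsilon^2K^{-2k}\leq2\epsilon^6|I|$.
\item The cells of $\cU$ of level $k$ have total length at most $\epsilon^4K^{-2k(1-\alpha)}=\epsilon^4(1-q)^k\leq\epsilon^4Z_k$.
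\end{enumerate}
Finally, the inductive assumption gives
$$
Z_j\leq(1-2\lambda_+\epsilon^2)^{-2d}Z_k\leq(1+C\epsilon^2|\log\epsilon|)Z_k.
$$
Thus $Z_k-Z_{k+1}\leq(\lambda_+\epsilon^2+C\epsilon^4|\log\epsilon|)Z_k$, with $C$ independent of $C_1$. Taking $C_1=C$ proves \eqref{EqLowerInduction}, and part (1) follows.

\subsection{Proof of upper bound}

Now obtain $E_k=E_k(X)$ from $[0,1[$ by removing the sets $D^-(v)$ for $v$ of level in $[0,k[$. If $s\in\bad(X,\epsilon)$ and $I\ni s$ is a cell of sufficiently high level, then renormalization sends $s$ into $\bigcap_kE_k(X_I)$. There are countably many cells. It therefore suffices to bound the upper box dimension of $\bigcap_kE_k(X)$ for every $X\in\cZ$.

Let $k\geq4d$ and $j:=k-2d$. Call a vector $v$ of level $k$ \emph{free} if $\Delta(v)\cap\Delta(w)=\emptyset$ for all $w\neq v$ with $K^j\leq y(w)\leq y(v)$. The intervals $\Delta(v)$ of the free vectors are pairwise disjoint. If $v$ is free and $\Delta(v)\subset E_j$, then $D^-(v)\subset E_k\setminus E_{k+1}$. We bound the contribution of all other vectors to the sum in \eqref{EqCount}.

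Let $I\subset E_j$ be a cell of level $k-d$. If $\sigma(v)\in I$ and $\Delta(v)\not\subset I$, then $\Delta(v)$ contains an endpoint of $I$. This happens for at most two free vectors, and each has $y(v)^{-2}\leq\epsilon^4|I|$. So the free vectors with $\Delta(v)\not\subset E_j$ contribute at most $2\epsilon^4Z_j$.

The vectors that are not free and have slope in a given cell $I'$ of level $j$ contribute $|I'|\,Q_{\epsilon,2d}(X_{I'})$. We sum over all $I'\subset E_{j-2d}$. This set contains $E_j$ and is a union of cells of level $j-d$. By \eqref{EqRenormalization} and OVL, the total is at most $\omega Z_{j-2d}+b\epsilon^2M_{j-2d}$.

Combining these bounds with \eqref{EqHoles}, \eqref{EqCount} and $Z_k\leq Z_j\leq M_j$, we get
\begin{equation}\label{EqUpperRecursion}
Z_{k+1}\leq(1-\lambda_-\epsilon^2)Z_k+\omega\epsilon^2Z_{k-4d}+C\epsilon^4(M_{k-2d}+M_{k-4d}).
\end{equation}
Put $q:=(\lambda_--\omega)\epsilon^2-C_2\epsilon^4|\log\epsilon|$, with $C_2$ chosen below. If $q\leq0$ there is nothing to prove. So we may assume $\omega\leq\lambda_-$ and $0<q\leq\lambda_-\epsilon^2\leq1/4$. Choose $L$ such that
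\begin{equation}\label{EqUpperInduction}
Z_i\leq L(1-q)^i,\qquad M_i\leq4bL(1-q)^i
\end{equation}
for $i\leq4d$. Suppose that \eqref{EqUpperInduction} holds for all $i\leq k$, where $k\geq4d$. The bound for $M_{k+1}$ follows from \eqref{EqDrift}. By \eqref{EqUpperRecursion},
$$
\frac{Z_{k+1}}{L(1-q)^k}\leq1-\lambda_-\epsilon^2+\frac{\omega\epsilon^2+C\epsilon^4}{(1-\lambda_-\epsilon^2)^{4d}}\leq1-(\lambda_--\omega)\epsilon^2+C\epsilon^4|\log\epsilon|.
$$
Taking $C_2=C$, we obtain \eqref{EqUpperInduction} for all $i$. So $E_k$ consists of at most $LK^{2(k+d)}(1-q)^k$ cells of length $K^{-2(k+d)}$. The upper box dimension of $\bigcap_kE_k$ is then at most $1-q/(2\log K)$. Theorem \ref{ThmAbstract} is proved.

\section{Counting on every surface: proof of Theorem \ref{ThmProperties}, part (1)}\label{SecEvery}

In this section and the next we fix $\cM$, and write $\mu=\mu_\cM$ and $c=c(\cM)$. By \eqref{EqSV} we have $\mu(F_K)=c\log K$.

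\subsection{Height functions}

A Borel function $\phi$ with values in $[0,\infty]$ is \emph{moderate} if $\phi(gY)\leq C\phi(Y)$ for all $Y$, with $C$ uniform for $g$ in compact subsets of $G$. A \emph{height function} is a moderate function $V\geq1$ for which there is $b$ such that $P_KV\leq V/2+b$ for all large $K$. A finite sum of height functions is a height function. Put
$$
A_t\phi(Y):=\frac1{2\pi}\int_0^{2\pi}\phi(g_tr_\theta Y)\,d\theta.
$$

\begin{lemma}\label{LemModerate}
If $\phi$ is moderate and $t=\log K$, then
$$
P_K\phi(Y)\leq C\int_0^1\phi(g_tu_{-s}Y)\,ds\leq C'A_t\phi(Y),
$$
where $C,C'$ depend only on the constants in the definition of moderate.
\end{lemma}

\begin{proof}
The first inequality follows from $g_tu_{-j/K^2}=u_{K^2s-j}\,g_tu_{-s}$, used for $0\leq K^2s-j<1$. For the second, substitute $s=\tan\theta$ and use the identity
\begin{equation}\label{EqCircleHorocycle}
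g_tu_{-\tan\theta}=\begin{pmatrix}1/\cos\theta&0\\-e^{-2t}\sin\theta&\cos\theta\end{pmatrix}g_tr_\theta.
\end{equation}
The matrix on the right stays bounded for $0\leq\theta\leq\pi/4$ and $t\geq0$.
\end{proof}

Let $N(Y,r):=\sharp\{v\in\Lambda(Y);|v|\leq r\}$ and $V_p:=(2/\sys)^p$. The function $V_p$ is moderate. By \eqref{EqSV} we have $\mu\{\sys<r\}\leq\pi cr^2/2$, so $V_p\in L^{p'}(\mu)$ whenever $pp'<2$. We use the following known results.
\begin{itemize}
\item[(R1)] For $p>1$ and $r_0>0$ there is $C$ such that $N(Y,r)\leq C(r/\sys(Y))^p$ for all $Y\in\cH$ and $r\leq r_0$ \cite[Theorem 5.1]{EM}.
\item[(R2)] For $1<p<5/4$ there is $C$ such that $\int_0^1V_p(g_tu_sY)\,ds\leq Ce^{-t/2}V_p(Y)+C$ for all $Y\in\cH$ and $t\geq0$. This is due to Eskin--Masur and Athreya \cite{EM,At}; see \cite[\S~6]{AG} for this form.
\item[(R3)] For each affine invariant submanifold $\cN$ there is a moderate function $f_\cN:\cH\to[1,\infty]$, infinite exactly on $\cN$, whose sublevel sets are relatively compact in $\cH\setminus\cN$. There is $b$ such that, for each $\zeta>0$, we have $A_tf_\cN\leq\zeta f_\cN+b$ for all large $t$ \cite[Proposition 2.13]{EMM}.
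\item[(R4)] A probability measure on $\cH$ invariant under all $g_t$ and $u_s$ is a countable convex combination of affine measures (\cite[Theorem 1.4]{EMi}, \cite[Proposition 2.16]{EMM}). Each affine measure is ergodic for $u_1$, by the Mautner phenomenon.
\item[(R5)] Given $\phi\in C_c(\cM)$ and $\eta>0$, there are finitely many proper affine invariant submanifolds of $\cM$ such that any affine invariant submanifold $\cM'\subset\cM$ with $|\mu_{\cM'}(\phi)-\mu(\phi)|\geq\eta$ lies in one of them \cite[Theorem 2.3 and Lemma 3.4]{EMM}.
\end{itemize}

By Lemma \ref{LemModerate}, the functions $f_\cN$, and $V_p$ for $1<p<5/4$, are height functions. Let $V$ be any height function. For some $n_0$ we have $P_2^{n_0}V\leq V/2+b$, and $P_2^iV\leq CV$ for $i<n_0$. Hence $P_2^kV\leq C2^{-k/n_0}V+C$, and in particular
\begin{equation}\label{EqHeight}
P_2^kV\leq CV,\qquad\sum_{k<n}P_2^kV\leq C(V+n).
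\end{equation}
By (R1) we have $F_2\leq CV_p$. So for $1<p<5/4$
\begin{equation}\label{EqQuadratic}
P_2^kF_2\leq CV_p\quad(k\geq0),\qquad N(Y,r)\leq Cr^2V_p(Y)\quad(r\geq1).
\end{equation}
The second bound follows from the first, from \eqref{EqRenormalization} and from (R1), by covering the plane with eight rotated copies of the sector $0\leq\sigma<1$.

\subsection{Uniform equidistribution}

\begin{proposition}\label{PropEquidistribution}
Let $\phi$ be a Borel function on $\cM$, continuous at $\mu$-almost every point, such that $\phi/V_{11/10}$ is bounded. For any $\eta>0$ there are a finite union $\cN$ of proper affine invariant submanifolds of $\cM$, a height function $V\geq V_{6/5}$ which is finite outside $\cN$, and a constant $C$, such that for all $Y\in\cM$ and $n\geq1$
\begin{equation}\label{EqEquidistribution}
\Big|\sum_{k<n}P_2^k\phi(Y)-n\mu(\phi)\Big|\leq\eta n+CV(Y).
\end{equation}
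\end{proposition}

\begin{proof}
\emph{The case $\phi\in C_c(\cM)$.} Let $\cN_1,\dots,\cN_l$ be given by (R5) for $\eta/2$. Put $\cN:=\bigcup_j\cN_j$ and $V:=V_{6/5}+\sum_jf_{\cN_j}$. If no constant $C$ works, there are $Y_i$ and $n_i$ violating \eqref{EqEquidistribution} with $C=i$. Since $\phi$ is bounded, $V(Y_i)/n_i\to0$, and so $n_i\to\infty$. Define probability measures by
$$
\nu_i(\psi):=\frac1{n_i}\sum_{k<n_i}P_2^k\psi(Y_i).
$$
By \eqref{EqHeight} the sequence $\nu_i(V)$ is bounded. So a subsequence of $(\nu_i)$ converges to a probability measure $\nu$ on $\cM$ with $\nu(\cN)=0$ and $|\nu(\phi)-\mu(\phi)|\geq\eta$.

We have $\nu(P_2\psi)=\nu(\psi)$ for $\psi\in C_c(\cM)$. Also $\nu$ is $u_1$-invariant, because $P_2^k\psi(Y)$ is an average of $\psi$ over $4^k$ consecutive points of a $u_1$-orbit. Hence $\nu':=\int_0^1(u_{-s})_*\nu\,ds$ is invariant under all $u_s$, and
$$
\nu'=\frac14\sum_{j=0}^3\int_0^1\big(g_{\log2}\,u_{-(j+s)/4}\big)_*\nu\,ds=(g_{\log2})_*\nu'.
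$$
So the average $\nu''$ of $(g_t)_*\nu'$ over $0\leq t\leq\log2$ is invariant under both flows. By (R4) it is a countable convex combination of affine measures.

Suppose a countable convex combination of $u_1$-ergodic measures is written as an average of $u_1$-invariant probability measures. By uniqueness of the ergodic decomposition, almost all of the latter are convex combinations of the same ergodic measures. Applied to $\nu''$, this shows that some $(g_t)_*\nu'$ is $G$-invariant, so $\nu'=\nu''$. Applied to $\nu'$, it shows in the same way that $\nu=\nu'$.

Thus $\nu$ is a convex combination of measures $\mu_{\cM'}$ with $\cM'\subset\cM$ and $\cM'\not\subset\cN$. This gives $|\nu(\phi)-\mu(\phi)|\leq\eta/2$, a contradiction.

\emph{The general case.} Given $\zeta>0$, choose $\chi\in C_c(\cM)$ with $|(1-\chi)\phi|\leq\zeta V_{6/5}$. By \eqref{EqHeight}, the function $(1-\chi)\phi$ contributes at most $C\zeta(n+V_{6/5})$ to the left side of \eqref{EqEquidistribution}, with $C$ independent of $\zeta$. Fix $\zeta$ with $C\zeta\leq\eta/3$. The function $\chi\phi$ is bounded, compactly supported and almost everywhere continuous. So there are $\phi^\pm\in C_c(\cM)$ with $\phi^-\leq\chi\phi\leq\phi^+$ and $\mu(\phi^+-\phi^-)\leq\eta/3$. Apply the first case to $\phi^\pm$ with $\eta/3$, and add the two height functions.
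\end{proof}

\subsection{Continuity of the counting functions}

Define
$$
W(Y):=\min\big\{|v\wedge w|\ ;\ v,w\in\Lambda(Y),\ v\neq\pm w,\ |v|,|w|\leq4\big\}\in\,]0,\infty].
$$

\begin{lemma}\label{LemContinuity}
The restrictions of $F_2$ and $W$ to $\cM$ are continuous at $\mu$-almost every point.
\end{lemma}

\begin{proof}
Work in period coordinates, away from the self-intersections of $\cM$. For two integral relative homology classes, the wedge product of their holonomies is a homogeneous quadratic polynomial. On the linear subspace defining $\cM$ it vanishes either identically or on a null set. So almost every $Y$ has the following property: two classes with parallel holonomies on $Y$ have parallel holonomies on all nearby surfaces of $\cM$. Fix such a $Y$ and let $Y_i\to Y$ in $\cM$.

Let $v_i\in\Lambda(Y_i)$ be a bounded sequence. Along a subsequence, the corresponding saddle connections converge to a chain $\gamma_1,\dots,\gamma_l$ of saddle connections of $Y$ with a common oriented direction, and $v_i=\sum_j\hol(\gamma_j,Y_i)$. The $\gamma_j$ persist as saddle connections of $Y_i$ and remain parallel. Since $v_i$ is shortest in its direction, $l=1$. A saddle connection of $Y$ parallel to $\gamma_1$ and strictly shorter would also persist and remain parallel, so there is none. Thus the limit $\hol(\gamma_1,Y)$ belongs to $\Lambda(Y)$.

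If two such sequences have the same limit, then their terms are eventually parallel by the choice of $Y$, hence equal. Finally, every $v\in\Lambda(Y)$ is such a limit. Indeed its saddle connection persists, and by the previous paragraph the vectors of $\Lambda(Y_i)$ pointing along it can accumulate only at $v$.

So the counting measure of $\Lambda(Y_i)$ converges vaguely to that of $\Lambda(Y)$. By \eqref{EqSV}, for almost every $Y$ no vector of $\Lambda(Y)$ lies on the circle $|v|=4$ or on the boundary of the trapezoid defining $F_2$. The Lemma follows.
\end{proof}

\subsection{Overlaps}

An overlap forces either a pair of nearly parallel saddle connections or an earlier visit to the thin part. Both are rare.

\begin{lemma}\label{LemOverlap}
For $K=2$, $0<\epsilon\leq\xi\leq1$ and $k\geq0$ we have
$$
Q_{\epsilon,k}\leq P_2^k\big(F_2\one_{W<\xi}\big)+C(k+1)\,\epsilon^{1/10}\,V_{6/5},
$$
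where $C$ depends only on $\cH$.
\end{lemma}

\begin{proof}
Let $v$ be counted by $Q_{\epsilon,k}(Y)$ and overlapped by $w$. Then
\begin{equation}\label{EqClose}
|\sigma(v)-\sigma(w)|<\epsilon^2/y(w)^2.
\end{equation}
This relation is preserved by renormalization.

Suppose first that $y(w)\geq\epsilon y(v)$. Let $I$ be the cell of level $k$ containing $\sigma(v)$, and let $v',w'$ be the images of $v,w$ in $\Lambda^+(Y_I)$. Then $|v'|<4$ and $\epsilon\leq y(w')<2$. By \eqref{EqClose}, the horizontal component of $w'$ has modulus at most $y(w')+\epsilon^2/y(w')\leq3$, so $|w'|<4$. Moreover $0<|v'\wedge w'|<\epsilon^2y(v)/y(w)\leq\epsilon$. Thus $W(Y_I)<\xi$. By \eqref{EqRenormalization}, these vectors contribute at most the first term.

Suppose now that $1\leq y(w)<\epsilon y(v)$. Define $i$ by $2^i\leq y(w)/\epsilon<2^{i+1}$, so that $0\leq i\leq k$. Let $I$ be the cell of level $i$ containing $\sigma(v)$. The image of $w$ in $\Lambda^+(Y_I)$ has height in $[\epsilon,2\epsilon[$, and by \eqref{EqClose} its slope lies in $[-2,2]$. Hence $\sys(Y_I)<5\epsilon$. By \eqref{EqRenormalization}, \eqref{EqQuadratic} and \eqref{EqHeight}, these vectors contribute at most
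$$
\sum_{i=0}^kP_2^i\big(\one_{\sys<5\epsilon}\,P_2^{k-i}F_2\big)\leq C\sum_{i=0}^kP_2^i\big(\one_{\sys<5\epsilon}\,V_{11/10}\big)\leq C(k+1)\,\epsilon^{1/10}\,V_{6/5}.
$$
In the last step we used $V_{11/10}\leq C\epsilon^{1/10}V_{6/5}$ on $\{\sys<5\epsilon\}$.
\end{proof}

\subsection{End of the proof}

Put $\eta':=\eta/6$. Since $W>0$, we can choose $\xi\in\,]0,1[$ such that $\mu\{W=\xi\}=0$ and the function $\psi:=F_2\one_{W<\xi}$ satisfies $\mu(\psi)\leq\eta'$. By Lemma \ref{LemContinuity}, Proposition \ref{PropEquidistribution} applies to $F_2$ and to $\psi$. Adding the height functions, we get $\cN$, $V\geq V_{6/5}$ and $C_0$ such that on $\cZ:=\cM\setminus\cN$, for every $n$,
$$
|F_{2^n}-cn\log2|\leq\eta'n+C_0V,\qquad\Psi_n:=\sum_{i<n}P_2^i\psi\leq2\eta'n+C_0V.
$$
Let $b_0$ be the constant of the height function $V$. Fix $n$ so large that $2b_0C_0\leq\eta'n$ and that $K:=2^n$ satisfies $P_KV\leq V/2+b_0$. This is REC. Write $P=P_K$ and $\tau=1/2$. Since $P^kV\leq2^{-k}V+2b_0$, we get
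$$
|P^kF_K-c\log K|\leq2\eta'n+C_02^{-k}V,\qquad P^k\Psi_n\leq3\eta'n+C_02^{-k}V.
$$
Summing Lemma \ref{LemOverlap} over $2dn\leq k<2dn+n$ gives $Q^K_{\epsilon,2d}\leq P^{2d}\Psi_n+Cd\epsilon^{1/10}V$, with $C$ independent of $\epsilon$. As $d\epsilon^{1/10}\to0$, for small $\epsilon$ we have
$$
P^dQ^K_{\epsilon,2d}\leq3\eta'n+C_0\epsilon^2V+Cd\epsilon^{1/10}(\epsilon^2V+2b_0)\leq4\eta'n+(C_0+1)\epsilon^2V.
$$
Since $4\eta'n\leq\eta\log K$, properties CNT and OVL hold with $b:=b_0+C_0+1$. Part (1) of Theorem \ref{ThmProperties} is proved.

\section{Counting on almost every surface: proof of Theorem \ref{ThmProperties}, part (2)}\label{SecAlmostEvery}

In this section functions are defined on $\cM$, constants may depend on $\cM$, and $\|\cdot\|_p$ is the norm of $L^p(\mu)$. We use two more known results.
\begin{itemize}
\item[(R6)] The action of $G$ on $L^2(\mu)$ has a spectral gap \cite{AG}. Consequently (see \cite[\S~3]{NRW}) there are $C$ and $0<\kappa<1$ such that $|\langle\phi\circ g,\psi\rangle|\leq C\|g\|^{-\kappa}\|\phi\|_2\|\psi\|_2$ for all $g\in G$ and all ${\rm SO}(2)$-eigenfunctions $\phi,\psi$ of mean zero.
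\item[(R7)] The surfaces having two non-parallel saddle connections of lengths at most $r_1$ and $r_2$ form a set of $\mu$-measure $O(r_1^2r_2^2)$ \cite[Theorem 1.1]{Do}.
\end{itemize}

\subsection{Recurrence from the spectral gap}

Let $\rho$ be the probability measure on $G$ proportional to $\|g\|^{-3}dg$, where $\|g\|$ is the operator norm. For a Borel function $\phi\geq0$ in $L^{3/2}(\mu)$ and an integer $L\geq2$, put
$$
\cS\phi(Y):=\int\phi(gY)\,d\rho(g),\qquad T_L\phi:=\big|B_{\log L}\phi-\mu(\phi)\big|.
$$
Here $B_t\phi(Y)$ is the average of $\phi(r_{\theta'}g_tr_\theta Y)$ over $\theta$ and $\theta'$. By (R6), the operator $\phi\mapsto B_t\phi-\mu(\phi)$ has norm $O(e^{-\kappa t})$ on $L^2$. It has norm at most $2$ on $L^1$. Interpolation gives
\begin{equation}\label{EqGap}
\|T_L\phi\|_{3/2}\leq CL^{-\kappa/2}\|\phi\|_{3/2}.
\end{equation}
We have $\cS\phi(gY)\leq\|g\|^3\cS\phi(Y)$, so $\cS\phi$ is moderate with absolute constants. Convolution of ${\rm SO}(2)$-bi-invariant measures on $G$ is commutative, so $A_t\cS=B_t\cS=\cS B_t$. By Lemma \ref{LemModerate} there is an absolute constant $C_3$ such that, at every point,
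\begin{equation}\label{EqSmoothing}
P_L\cS\phi\leq C_3\,\mu(\phi)+C_3\,\cS T_L\phi.
\end{equation}
From now on we fix $K$ so large that $4C_3\|T_K\phi\|_{3/2}\leq\|\phi\|_{3/2}$ for all $\phi$, and write $P=P_K$.

\begin{lemma}\label{LemDomination}
For any Borel function $h\geq0$ in $L^{3/2}(\mu)$ there is a function $V\geq1+\cS h$ which is finite on a $G$-invariant set of full measure and satisfies {\rm REC}.
\end{lemma}

\begin{proof}
Put $h_0:=1+h$ and $h_{i+1}:=2C_3T_Kh_i$. Then $\|h_{i+1}\|_{3/2}\leq\frac12\|h_i\|_{3/2}$. So $V:=\cS(\sum_ih_i)$ is finite almost everywhere. It is moderate, so the set where it is finite is invariant. By \eqref{EqSmoothing},
$$
PV\leq C_3\sum_i\mu(h_i)+\frac12\sum_i\cS h_{i+1}\leq b+V/2
$$
for a finite constant $b$.
\end{proof}

\subsection{Counting in the mean}

\begin{lemma}\label{LemMeanCount}
There are $C$ and $\tau_1<1$ with the following property. For $1/2\leq\alpha<\beta\leq2K$, let $\Phi(Y)$ be the sum of $y(v)^{-2}$ over $v\in\Lambda^+(Y)$ with $\alpha\leq y(v)<\beta$ and $0\leq\sigma(v)<1$. Then $\|P^k\Phi-\mu(\Phi)\|_{3/2}\leq C\tau_1^k$ for all $k\geq0$.
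\end{lemma}

\begin{proof}
Let $M\geq1$ and $\Phi_M:=\min\{\Phi,M\}$. Since $\Phi\leq CV_{11/10}\in L^{7/4}(\mu)$, we have $\|\Phi-\Phi_M\|_{3/2}\leq CM^{-1/6}$. By \eqref{EqSV},
$$
\|\Phi_M\circ r_\theta-\Phi_M\|_2^2\leq M\|\Phi\circ r_\theta-\Phi\|_1\leq CM|\theta|.
$$
Write $\Phi_M-\mu(\Phi_M)=\sum_{n\in\ZZ}\phi_n$, where $\phi_n\circ r_\theta=e^{in\theta}\phi_n$. Averaging the last bound over $|\theta|\leq M^{-2}$ gives $\sum_{|n|>M^2}\|\phi_n\|_2^2\leq C/M$. For each $n$, (R6) gives
$$
\|P^k\phi_n\|_2^2=K^{-4k}\sum_{0\leq i,j<K^{2k}}\langle\phi_n\circ u_{i-j},\phi_n\rangle\leq CK^{-2\kappa k}M^2.
$$
The operator $P$ has norm at most one on every $L^p(\mu)$. Therefore
$$
\|P^k\Phi-\mu(\Phi)\|_{3/2}\leq C\big(M^{-1/6}+M^3K^{-\kappa k}\big).
$$
Take $M=K^{\kappa k/4}$.
\end{proof}

\subsection{Overlaps in the mean}

Fix $\delta>0$ and an integer $i\geq-1$. Let $\Lambda_{i,\delta}(Y)$ be the set of $v\in\Lambda^+(Y)$ for which there is $w\in\Lambda^+(Y)$ with
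$$
w\neq v,\qquad2^i\leq y(v)/y(w)<2^{i+1},\qquad|\sigma(v)-\sigma(w)|<\delta/y(w)^2.
$$
These conditions are invariant under the group generated by the $g_t$ and $u_s$. This group acts transitively on the upper half plane and preserves area. So the $\mu$-average of the counting measure of $\Lambda_{i,\delta}(Y)$ is a constant $c_{i,\delta}$ times Lebesgue measure.

\begin{lemma}\label{LemMeanOverlap}
For $0<\eta<1$ we have $c_{i,\delta}\leq C_\eta2^{i\eta}\delta$. If $\cM$ is the orbit of a Veech surface, then $c_{i,\delta}\leq C\delta$.
\end{lemma}

\begin{proof}
Put $a:=(2^i\delta)^{1/2}$ and $r:=8a$. Let $\cE_r$ be the set of surfaces with two non-parallel saddle connections of length at most $r$. Define
$$
\widetilde N(Y,r):=\sum_{w\in\Lambda(Y),\ |w|\leq r}\frac r{|w|},
\quad\text{so that}\quad
N(Y,r)\leq\widetilde N(Y,r)\leq\sum_{j\geq0}2^{j+1}N(Y,2^{-j}r).
$$
We compute $c_{i,\delta}$ on the trapezoid $a\leq y<2a$, $0\leq\sigma<1$, whose area is $3a^2/2$. Let $v\in\Lambda_{i,\delta}(Y)$ lie in it, and let $w$ be as above. Then $2^{-i-1}a<y(w)\leq2^{1-i}a$, and the horizontal component of $w$ has modulus at most $y(w)+\delta/y(w)\leq6a$. So $|v|,|w|\leq r$ and $Y\in\cE_r$.

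The set $\cE_r$, the function $N(\cdot,r)$ and the measure $\mu$ are rotation invariant. For a given $w$, the vertical component of $r_\theta w$ has modulus at most $2^{1-i}a$ for a proportion $O(2^{-i}r/|w|)$ of the angles $\theta$. Averaging over rotations gives
\begin{equation}\label{EqPair}
c_{i,\delta}\leq\frac C{r^2}\int_{\cE_r}N(Y,r)\min\big\{1,2^{-i}\widetilde N(Y,r)\big\}\,d\mu(Y).
\end{equation}

The integrand is at most $2^{-i(1-\eta)}\widetilde N^{2-\eta}$. Choose $p\in\,]1,5/4[$ with $p(2-\eta)<2$. If $r\geq1$, then $\widetilde N\leq Cr^2V_p$ by (R1) and \eqref{EqQuadratic}, so $\int\widetilde N^{2-\eta}d\mu\leq Cr^4$. If $r\leq1$, then $\widetilde N\leq C(r/\sys)^p$ by (R1). By (R7), the set $\cE_r\cap\{\sys\leq2^{-j}r\}$ has measure $O(4^{-j}r^4)$. Hence
$$
\int_{\cE_r}\widetilde N^{2-\eta}\,d\mu\leq C\sum_{j\geq0}2^{jp(2-\eta)}4^{-j}r^4\leq Cr^4.
$$
In both cases $c_{i,\delta}\leq C2^{-i(1-\eta)}r^2=64C\,2^{i\eta}\delta$.

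On the orbit of a Veech surface there is $\kappa_0>0$ such that $|v\wedge w|\geq\kappa_0$ for all non-parallel $v,w\in\Lambda(Y)$; see \cite{SW}. So the directions of the vectors of length at most $r$ are $\kappa_0r^{-2}$-separated, and $\cE_r=\emptyset$ unless $r^2\geq\kappa_0$. Thus $N(Y,r)\leq Cr^2$ on $\cE_r$. Moreover $\int\widetilde N\,d\mu=2\pi cr^2$ by \eqref{EqSV}. Now \eqref{EqPair} gives $c_{i,\delta}\leq C2^{-i}r^2=64C\delta$.
\end{proof}

\subsection{End of the proof}

Fix $\tau\in[1/2,1[$ with $\tau^5\geq\tau_1$ and $\tau^2\geq K^{-\kappa/2}$.

\emph{Counting.} For $k\geq0$ put $\xi:=\tau^k/4$. Let $\Phi_k^\pm(Y)$ be the sum of $y(v)^{-2}$ over $v\in\Lambda^+(Y)$ with
$$
1\mp\xi\leq K^{-k}y(v)<K\pm\xi,\qquad\mp\xi\leq\sigma(v)<1\pm\xi.
$$
An upper triangular matrix $g^\pm\in G$ maps this range of slopes onto $[0,1[$ and multiplies heights by $\sqrt{1\pm2\xi}$. Thus $\Phi_k^\pm=(1\pm2\xi)(P^k\Phi)\circ g^\pm$ for a function $\Phi$ as in Lemma \ref{LemMeanCount}. So the function
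$$
e_k:=|\Phi_k^+-\mu(\Phi_k^+)|+|\Phi_k^--\mu(\Phi_k^-)|
$$
satisfies $\|e_k\|_{3/2}\leq C\tau^{5k}$. By \eqref{EqSV} we have $\mu(\Phi_k^\pm)=c\log K+O(\xi)$. For all $g$ in a ball of radius $\xi/C$ around the identity,
$$
(1-\xi)\,\Phi_k^-(gY)\leq P^kF(Y)\leq(1+\xi)\,\Phi_k^+(gY).
$$
This ball has $\rho$-measure of order $\xi^3$. Averaging over it, we get
\begin{equation}\label{EqPointwiseCount}
|P^kF-c\log K|\leq C\tau^k+C\tau^{-3k}\,\cS e_k.
\end{equation}

\emph{Overlaps.} For $d\geq1$ put $\delta:=4\tau^d$. Let $\widetilde Q_d(Y)$ be the sum of $y(v)^{-2}$ over the vectors $v$ with $|\sigma(v)|\leq2$ and $K^{2d}/2\leq y(v)\leq2K^{2d+1}$ which belong to some $\Lambda_{i,\delta}(Y)$ with $1/2\leq2^i\leq4K^{2d+1}$. By \eqref{EqQuadratic} we have $\widetilde Q_d\leq CV_{11/10}$. So by \eqref{EqGap} the function $e'_d:=T_{K^d}\widetilde Q_d$ satisfies $\|e'_d\|_{3/2}\leq C\tau^{2d}$.

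Now let $d=d(\epsilon)$, so that $2\epsilon^2\leq\delta\leq4\epsilon^2$. The vectors $v,w$ in the definition of $Q_{\epsilon,2d}$ satisfy \eqref{EqClose} and have slopes in $[-1,2]$. Any $g$ in a small fixed neighborhood of the identity changes their heights by a factor close to one, and preserves $|v\wedge w|=y(v)y(w)|\sigma(v)-\sigma(w)|$. Hence $Q_{\epsilon,2d}(Y)\leq2\widetilde Q_d(gY)$ for such $g$, and so $Q_{\epsilon,2d}\leq C\cS\widetilde Q_d$. By \eqref{EqSmoothing} with $L=K^d$,
\begin{equation}\label{EqPointwiseOverlap}
P^dQ_{\epsilon,2d}\leq C\mu(\widetilde Q_d)+C\,\cS e'_d.
\end{equation}

\emph{Choice of $V$.} Apply Lemma \ref{LemDomination} to
$$
h:=\sum_{k\geq0}\tau^{-4k}e_k+\sum_{d\geq1}\tau^{-d}e'_d\in L^{3/2}(\mu),
$$
and put $\cZ:=\{V<\infty\}$. After enlarging $b$, inequality \eqref{EqPointwiseCount} gives CNT with $\lambda_\pm=c\log K$, and \eqref{EqPointwiseOverlap} gives OVL with
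$$
\omega=C\mu(\widetilde Q_d)\leq C\sum_{-1\leq i\leq C|\log\epsilon|}c_{i,\delta}.
$$
By Lemma \ref{LemMeanOverlap}, applied with a small multiple of $\eta$, this is $O_\eta(\epsilon^{2-\eta})$. In the Veech case it is $O(\epsilon^2|\log\epsilon|)$, and $\cZ=\cM$ because $\cM$ is a single orbit. Theorem \ref{ThmProperties} is proved.

\section{Bounded geodesics in moduli space}\label{SecGeodesics}

\subsection{From slopes to directions}

We need the following form of the Dani correspondence; compare \cite[\S~5.1]{MTW}.

\begin{lemma}\label{LemDani}
Let $|\theta|<\pi/2$ and $s=\tan\theta$.
\begin{enumerate}
\item If $s\in\bad(X,\epsilon)$ and $s$ is not the slope of a saddle connection, then $\theta\in\bad^{dyn}(X,\epsilon)$.
\item If $\theta\in\bad^{dyn}(X,\epsilon)$, then $s\in\bad(X,\epsilon')$ for all $\epsilon'<\epsilon$.
\end{enumerate}
\end{lemma}

\begin{proof}
As $t\to\infty$, the lower triangular matrix in \eqref{EqCircleHorocycle} tends to $g_{-\log\cos\theta}$. So $\sys(g_tr_\theta X)$ and $\sys(g_tu_{-s}X)$ have the same lower limit. The systole is always attained by a vector of $\Lambda$. For $v\in\Lambda^+(X)$ we have
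$$
|g_tu_{-s}v|^2=e^{2t}y(v)^2|s-\sigma(v)|^2+e^{-2t}y(v)^2\geq2y(v)^2|s-\sigma(v)|.
$$
In case (1), the right side is at least $\epsilon^2$ for all $v$ above some height $L$. For $(x,y)\in\Lambda(X)$ with $0\leq y\leq L$, the numbers $|x-sy|$ are bounded away from zero by discreteness. So these vectors become uniformly long, and (1) follows.

If $s\in\Delta_{\epsilon'}(v)$, then $|g_tu_{-s}v|<\epsilon'$ when $e^t=\sqrt2\,y(v)/\epsilon'$. In case (2) this cannot happen for arbitrarily large heights.
\end{proof}

The tangent is locally bi-Lipschitz, and there are countably many saddle connections. So the lower bound in Theorem \ref{ThmAbstract} holds for $\bad^{dyn}(X,\epsilon)$. The upper bound holds for $\bad^{dyn}(X,\epsilon)$ with any $\epsilon'<\epsilon$ on the right side, and below we let $\epsilon'\to\epsilon$.

\subsection{Proof of Theorem \ref{ThmMain} and Corollary \ref{CorJarnik}}

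Let $\cM$ be an affine invariant submanifold, $c=c(\cM)$ and $0<\eta<c$. Let $\cZ=\cM\setminus\cN$ be given by part (1) of Theorem \ref{ThmProperties}. By Theorem \ref{ThmAbstract} and Lemma \ref{LemDani}, for small $\epsilon$ and uniformly in $X\in\cZ$,
\begin{equation}\label{EqFinal}
\frac{c-2\eta}2\,\epsilon^2-C\epsilon^4|\log\epsilon|\leq1-\dim\bad^{dyn}(X,\epsilon)\leq\frac{c+\eta}2\,\epsilon^2+C\epsilon^4|\log\epsilon|.
\end{equation}

Next we compare $c$ with $c(X)$. Let $\Sigma(X,L)$ be the sum of $y(v)^{-2}$ over $v\in\Lambda^+(X)$ with $1\leq y(v)<L$ and $0\leq\sigma(v)<1$. Then $\Sigma(X,K^n)=\sum_{k<n}P^kF(X)$. By CNT, for $X\in\cZ$ all limit points of $\Sigma(X,L)/\log L$ as $L\to\infty$ lie in $[c-\eta,c+\eta]$. The same argument applies to $\cM_X$ with arbitrarily small $\eta$, because $X$ lies in no proper affine invariant submanifold of $\cM_X$. So $\Sigma(X,L)/\log L\to c(X)$, and
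\begin{equation}\label{EqConstants}
|c(X)-c|\leq\eta\quad\text{for all }X\in\cZ.
\end{equation}

We now prove Theorem \ref{ThmMain} with $\cH$ replaced by $\cM$, by induction on $\dim\cM$. On $\cZ$, inequalities \eqref{EqFinal} and \eqref{EqConstants} give the required estimate with error $2\eta\epsilon^2$, and show that $c(X)$ is bounded away from $0$ and $\infty$. The set $\cN$ is empty or is a finite union of affine invariant submanifolds of smaller dimension, to which the inductive assumption applies. Since $\eta$ is arbitrarily small, the induction is complete. The stratum $\cH$ has finitely many components, each an affine invariant submanifold. Theorem \ref{ThmMain} is proved.

Taking $\eta=\frac14\inf_\cH c(X)$ in Theorem \ref{ThmMain} gives Corollary \ref{CorJarnik} for $\epsilon<\epsilon_0$. For $\epsilon_0\leq\epsilon\leq2$ the lower bound is trivial once $c_l\geq\epsilon_0^{-2}$. The upper bound follows after decreasing $c_u$, because the sets $\bad^{dyn}(X,\epsilon)$ decrease as $\epsilon$ grows.

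\subsection{Proof of Theorem \ref{ThmError}}

Insert in Theorem \ref{ThmAbstract} the values of $\lambda_\pm$ and the bounds on $\omega$ from part (2) of Theorem \ref{ThmProperties}. Lemma \ref{LemDani} then gives the stated estimates for every $X\in\cZ$.

\subsection{The measure of the thin part}

The last lemma justifies the reformulation given after Theorem \ref{ThmMain}. It is closely related to the regularity theorem of Avila, Matheus and Yoccoz \cite{AMY}.

\begin{lemma}\label{LemThin}
We have $\mu_\cM\{\sys<\epsilon\}\sim\frac\pi2c(\cM)\epsilon^2$ as $\epsilon\to0$.
\end{lemma}

\begin{proof}
The upper bound follows from \eqref{EqSV} and $\one_{\sys<\epsilon}\leq N(\cdot,\epsilon)/2$. For the lower bound put $e^t=1/\epsilon$, and write the measure as $\int A_t\one_{\sys<\epsilon}\,d\mu_\cM$. Fix $Y$. For small $\epsilon$, the set of $\theta$ with $\sys(g_tr_\theta Y)<\epsilon$ is a disjoint union of arcs, one for each $v\in\Lambda(Y)$ with $|v|<1$. The arc of $v$ has length asymptotic to $2\epsilon^2\sqrt{|v|^{-2}-1}$. By Fatou's lemma and \eqref{EqSV},
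$$
\liminf_{\epsilon\to0}\frac{\mu_\cM\{\sys<\epsilon\}}{\epsilon^2}\geq\frac{c(\cM)}\pi\int_{|v|<1}\sqrt{|v|^{-2}-1}\,dv=\frac\pi2\,c(\cM).
$$
\end{proof}

\begin{thebibliography}{AAEKMU}

\bibitem[AAEKMU]{AAEKMU}
H. Al-Saqban, P. Apisa, A. Erchenko, O. Khalil, S. Mirzadeh, C. Uyanik:
\emph{Exceptional directions for the Teichm\"uller geodesic flow and Hausdorff dimension}.
J. Eur. Math. Soc. 23 (2021). ArXiv:1711.10542.

\bibitem[At]{At}
J. S. Athreya:
\emph{Quantitative recurrence and large deviations for Teichm\"uller geodesic flow}.
Geom. Dedicata 119 (2006), 121--140.

\bibitem[AG]{AG}
A. Avila, S. Gou\"ezel:
\emph{Small eigenvalues of the Laplacian for algebraic measures in moduli space, and mixing properties of the Teichm\"uller flow}.
Ann. of Math. 178 (2013), 385--442.

\bibitem[AMY]{AMY}
A. Avila, C. Matheus, J.-C. Yoccoz:
\emph{${\rm SL}(2,\RR)$-invariant probability measures on the moduli spaces of translation surfaces are regular}.
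Geom. Funct. Anal. 23 (2013), 1705--1729.

\bibitem[BV]{BV}
D. Badziahin, S. Velani:
\emph{Multiplicatively badly approximable numbers and generalised Cantor sets}.
Adv. Math. 228 (2011), 2766--2796.

\bibitem[CCM]{CCM}
J. Chaika, Y. Cheung, H. Masur:
\emph{Winning games for bounded geodesics in moduli spaces of quadratic differentials}.
J. Mod. Dyn. 7 (2013), 395--427.

\bibitem[Do]{Do}
B. Dozier:
\emph{Measure bound for translation surfaces with short saddle connections}.
Geom. Funct. Anal. 33 (2023). ArXiv:2002.10026.

\bibitem[EM]{EM}
A. Eskin, H. Masur:
\emph{Asymptotic formulas on flat surfaces}.
Ergodic Theory Dynam. Systems 21 (2001), 443--478.

\bibitem[EMi]{EMi}
A. Eskin, M. Mirzakhani:
\emph{Invariant and stationary measures for the ${\rm SL}(2,\RR)$ action on moduli space}.
Publ. Math. IH\'ES 127 (2018), 95--324.

\bibitem[EMM]{EMM}
A. Eskin, M. Mirzakhani, A. Mohammadi:
\emph{Isolation, equidistribution, and orbit closures for the ${\rm SL}(2,\RR)$ action on moduli space}.
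Ann. of Math. 182 (2015), 673--721.

\bibitem[He]{He}
D. Hensley:
\emph{Continued fraction Cantor sets, Hausdorff dimension, and functional analysis}.
J. Number Theory 40 (1992), 336--358.

\bibitem[KKLM]{KKLM}
S. Kadyrov, D. Kleinbock, E. Lindenstrauss, G. A. Margulis:
\emph{Singular systems of linear forms and non-escape of mass in the space of lattices}.
J. Anal. Math. 133 (2017), 253--277.

\bibitem[KW]{KW}
D. Kleinbock, B. Weiss:
\emph{Bounded geodesics in moduli space}.
Int. Math. Res. Not. 2004, no. 30, 1551--1560.

\bibitem[Ku]{Ku}
J. Kurzweil:
\emph{A contribution to the metric theory of diophantine approximations}.
Czechoslovak Math. J. 1 (1951), 149--178.

\bibitem[Mar]{Mar}
L. Marchese:
\emph{Transfer operators and dimension of bad sets for non-uniform Fuchsian lattices}.
ArXiv:1812.11921.

\bibitem[MTW]{MTW}
L. Marchese, R. Trevi\~no, S. Weil:
\emph{Diophantine approximations for translation surfaces and planar resonant sets}.
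Comment. Math. Helv. 93 (2018), 225--289. ArXiv:1502.05007.

\bibitem[NRW]{NRW}
A. Nevo, R. R\"uhr, B. Weiss:
\emph{Effective counting on translation surfaces}.
Adv. Math. 360 (2020). ArXiv:1708.06263.

\bibitem[PS]{PS}
Y. Peres, W. Schlag:
\emph{Two Erd\H{o}s problems on lacunary sequences: chromatic number and Diophantine approximation}.
Bull. Lond. Math. Soc. 42 (2010), 295--300.

\bibitem[RS]{RS}
M. Rosenfeld, A. Shen:
\emph{Local obstructions in sequences revisited}.
Preprint (2025).

\bibitem[Si]{Si}
D. Simmons:
\emph{A Hausdorff measure version of the Jarn\'ik--Schmidt theorem in Diophantine approximation}.
Math. Proc. Cambridge Philos. Soc. 164 (2018). ArXiv:1509.03885.

\bibitem[SW]{SW}
J. Smillie, B. Weiss:
\emph{Characterizations of lattice surfaces}.
Invent. Math. 180 (2010), 535--557.

\bibitem[Ve]{Ve}
W. A. Veech:
\emph{Siegel measures}.
Ann. of Math. 148 (1998), 895--944.

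\end{thebibliography}
\end{document}
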